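\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hl}{H^{\ell^1}}
\newcommand{\Cl}{C^{\ell^1}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\pos}{{\rm pos}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Lip}{{\rm Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{deflem}[theorem]{Definition and Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Simplicial volume of products of two open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Simplicial volume was introduced by Gromov \cite{Gr}. For an oriented manifold $M$ without boundary it is the infimum $\|M\|$ of the $\ell^1$-norms of the locally finite real fundamental cycles. For closed manifolds it is multiplicative up to a constant:
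\begin{equation}\label{prod}
\|M_1\|\cdot\|M_2\|\;\leq\;\|M_1\times M_2\|\;\leq\;\binom{n_1+n_2}{n_1}\|M_1\|\cdot\|M_2\|,\qquad n_i=\dim M_i .
\end{equation}
Open manifolds behave differently. Gromov observed that a product of three open manifolds has simplicial volume zero (see \cite{FM} for a detailed proof in the tame case). Products of two open manifolds have remained a problem: it has not been known whether the product of two punctured tori has positive simplicial volume \cite{LS1}, \cite{FM}, \cite{LMR}.

The same gap appears among locally symmetric spaces of non-compact type and finite volume. The closed ones have positive simplicial volume \cite{LaS}, \cite{Bu1}, and so do those of $\Q$-rank one with amenable cusp groups \cite{LS2}, \cite{BKK}. In $\Q$-rank at least three the simplicial volume is zero, by a theorem of L\"oh and Sauer \cite{LS1}. To our knowledge it has not been determined whether a single space of $\Q$-rank two has positive simplicial volume.

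In this paper we solve the problem for products of two manifolds with amenable ends, and for a large class of spaces of $\Q$-rank two. In both cases the simplicial volume is positive, provided in the first case that it is positive for the factors. The method comes from Puschnigg's calculation of the local cyclic homology of $\ell^1(\Gamma)$ for hyperbolic groups $\Gamma$ \cite{Pu}.

Let us explain how it enters. Suppose that $M$ is the interior of a compact $n$-manifold $W$. A locally finite fundamental cycle of finite norm has a class in the $\ell^1$-homology $\Hl_n(W)$, and this class is unique modulo the image of
\begin{equation}\label{bdry}
\Hl_n(\partial W)\longrightarrow\Hl_n(W).
\end{equation}
For a product of three open manifolds the map (\ref{bdry}) is onto. For a product of two, $\pi_1(\partial W)$ still maps onto $\pi_1(W)$, but it acts on a tree. So we need to understand the $\ell^1$-homology of groups acting on trees.

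Puschnigg gets around $\ell^1$-homology by giving a simplex $x$ of size $|x|$ the weight $\lambda^{|x|}$, with $\lambda>1$ close to one. The subdivision of Bader, Furman and Sauer \cite{BFS} deforms the bar complex into a small subcomplex at a cost which is linear in $|x|$. Such a deformation is unbounded for each single norm, but it becomes bounded as soon as $\lambda$ is allowed to decrease. We construct a deformation of this kind for groups acting on trees. It disposes of all cycles of exponential decay.

What we add is a way to reach the exponentially weighted complexes from $\lambda=1$. We cut every edge of the tree with a small probability $p$ and discard what lies beyond the cuts. In degrees at least two this is a contractive chain map. It turns summable chains into chains of exponential decay, and it tends strongly to the identity as $p\to0$. Together the two steps give

\begin{theorem}\label{I1}
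Let a countable group $G$ act on a countable tree without inversions, with amenable edge stabilizers and finitely many orbits of vertices. For $n\geq3$ every class in $\Hl_n(G)$ is the sum of a class of seminorm zero and of classes coming from vertex stabilizers.
\end{theorem}

In particular the seminorm on the $\ell^1$-homology of a countable free group vanishes identically in degrees $n\geq3$. This is false in degree two \cite{Mi}. It also contrasts with bounded cohomology, which has many classes of positive seminorm in degree three \cite{So}, \cite{FPS}. Applying the theorem to $\partial W$ we obtain

\begin{theorem}\label{I2}
Let $M_1,M_2$ be the interiors of compact connected oriented manifolds $W_1,W_2$ with non-empty boundary. Suppose that the fundamental group of each component of $\partial W_i$ has amenable image in $\pi_1(W_i)$, and that $\|M_i\|<\infty$. Then the inequalities (\ref{prod}) hold. If $\Sigma_1,\Sigma_2$ are non-compact oriented hyperbolic surfaces of finite area, then
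\begin{equation}
\|\Sigma_1\times\Sigma_2\|\;=\;6\,\chi(\Sigma_1)\,\chi(\Sigma_2).
\end{equation}
\end{theorem}

Thus the product of two once-punctured tori has simplicial volume $6$. Some hypothesis on the ends is necessary, since the product of this manifold with a third punctured torus has simplicial volume zero.

\begin{theorem}\label{I3}
Let $M=\Gamma\backslash X$ be an arithmetic locally symmetric manifold of $\Q$-rank two. If $\Gamma$ meets the minimal rational parabolic subgroups in amenable groups, then $\|M\|>0$. If the underlying algebraic group is split over $\Q$, then $\|M\|/\vol(M)$ has the same value as for the closed quotients of $X$.
\end{theorem}

The first assertion covers $SL_3$, $Sp_4$ and $G_2$ over every number field. The second covers the torsion-free subgroups of finite index in $SL_3(\Z)$ and $Sp_4(\Z)$. So the rank bound of L\"oh and Sauer is optimal. The proof also gives positivity in $\Q$-rank one, with no assumption on the cusps. We do not decide the case of $\Q$-rank two with non-amenable minimal parabolic subgroups.

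Let us compare this with the approach through relative bounded cohomology, which is used in $\Q$-rank one. For a product it would require that the product of the two volume classes vanish in the bounded cohomology of $\partial W$. The known vanishing theorems for cup products, such as those of \cite{He} and \cite{BF}, concern special classes and do not provide this. We prove only that the product class vanishes on all $\ell^1$-cycles of $\partial W$. This is enough for the open manifold $M$. It gives no lower bound for the relative simplicial volume of $(W,\partial W)$.

Section 2 collects the results which we quote. The chain maps and homotopies attached to a tree are constructed in Section 3 and estimated in Section 4. Theorem \ref{I1} is proved in Section 5. Section 6 deals with fundamental cycles of open manifolds and with volume cocycles, and Section 7 contains the calculations of simplicial volume.

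\section{$\ell^1$-homology and simplicial volume}

All coefficients are real, and all groups are regarded as discrete unless we speak of continuous cochains.

\subsection{$\ell^1$-homology \cite{Gr}, \cite{Lo}, \cite{Fr}}

The completion of the singular complex of a space $Z$ in the $\ell^1$-norm is denoted by $\Cl_*(Z)$, and its homology by $\Hl_*(Z)$. The homology carries the quotient seminorm. We call a class {\bf null} if its seminorm is zero. The dual complex calculates the bounded cohomology $H^*_b(Z)$, and bounded classes vanish on null classes. By the Hahn--Banach theorem there exists for every $\alpha\in\Hl_n(Z)$ a bounded cocycle $\varphi$ with
\begin{equation}\label{HB}
\|\varphi\|_\infty\leq1,\qquad\langle\varphi,\alpha\rangle=\|\alpha\|.
\end{equation}
For groups the same definitions are applied to the bar complex. Inner automorphisms act trivially on both theories.

\begin{theorem}\label{mapping}
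\begin{itemize}
\item[a)] For a connected countable CW-complex $Z$ there are natural isometric isomorphisms $\Hl_*(Z)\simeq\Hl_*(\pi_1Z)$ and $H_b^*(Z)\simeq H_b^*(\pi_1Z)$, compatible with the pairing.
\item[b)] An epimorphism of groups with amenable kernel induces isometric isomorphisms in both theories. In particular, both vanish in positive degrees for amenable groups.
\item[c)] Restriction to a normal subgroup with amenable quotient is injective on bounded cohomology.
\end{itemize}
\end{theorem}

\subsection{Amenable actions \cite{Mo}, \cite{Lo}}

For a set $S$ let $C_*(S)$ be the complex of oriented chains of the full simplex on $S$. It is spanned by symbols $x=[x_0,\ldots,x_n]$ which are alternating in their entries. A symbol with a repeated entry is zero, and the others are called simplices. If a group $G$ acts on $S$, we write $\Cl_*(G,S)$ for the $\ell^1$-completion of the coinvariants of $C_*(S)$. In each degree this is the $\ell^1$-space on the set of those orbits of simplices whose orientation is not reversed by $G$.

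\begin{theorem}\label{amen}
Let $G$ be countable and let $S$ be a non-empty countable $G$-set with amenable stabilizers. Every equivariant map $G\to S$ induces an isometric isomorphism from $\Hl_*(G)$ to the homology of $\Cl_*(G,S)$. It does not depend on the chosen map.
\end{theorem}

The dual assertion is in \cite[Section 7.5]{Mo}. It implies the stated one by L\"oh's translation principle \cite[Theorem 1.1]{Lo}: a morphism of Banach chain complexes induces an isometric isomorphism in homology if its dual does so in cohomology. Any two equivariant maps are related by the prism homotopy, which is bounded.

\subsection{Lipschitz simplicial volume \cite{LS1}}

Let $M=\Gamma\backslash X$ be an oriented locally symmetric manifold of non-compact type and finite volume. A locally finite chain is {\bf Lipschitz} if its simplices have a common Lipschitz constant. Admitting only Lipschitz fundamental cycles one obtains the number $\|M\|_\Lip\geq\|M\|$. Geodesic straightening is an idempotent chain map $str$ which does not increase the $\ell^1$-norm.

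\begin{theorem}[L\"oh--Sauer]\label{LS}
\begin{itemize}
\item[a)] For every closed oriented quotient $N$ of $X$,
$$\|M\|_\Lip/\vol(M)=\|N\|/\vol(N)\in(0,\infty).$$
\item[b)] The map $str$ sends Lipschitz fundamental cycles to Lipschitz fundamental cycles.
\item[c)] The integral of the volume form over a smooth Lipschitz fundamental cycle of finite norm equals $\vol(M)$.
\end{itemize}
\end{theorem}

The positivity in a) is due to Lafont--Schmidt \cite{LaS} and Bucher \cite{Bu1} in higher rank. For $X={\mathbb H}^2\times{\mathbb H}^2$ the ratio is $3/(2\pi^2)$ by \cite{Bu2}.

\section{Controlled resolutions for groups acting on trees}

In Sections 3 and 4, $G$ is a countable group acting without inversions on a countable tree $T$. The tree need not be locally finite. We denote by $E$ its set of unoriented edges and by $V_0$ a set of representatives of the orbits of vertices.

\subsection{The resolution (after \cite{B6})}

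Consider the $G$-set
\begin{equation}
S\;=\;(G\times V_0)\,\sqcup\,E
\end{equation}
and the equivariant map $\pos:S\to T$ which sends $(g,v)$ to $gv$ and an edge to its midpoint. Note that a midpoint is the position of exactly one element of $S$. Removing the midpoint of an edge $e$ leaves two convex sets, the {\bf open sides} of $e$.

\begin{definition}
An edge {\bf separates} the simplex $x=[x_0,\ldots,x_n]$ if each of its two open sides contains some $\pos(x_i)$. The finite set of edges separating $x$ is denoted by $E(x)$. Its cardinality $|x|$ is the {\bf size} of $x$.
\end{definition}

The size is $G$-invariant, and $E(y)\subset E(x)$ for every face $y$ of $x$.

\subsection{Cutting the tree}

Let $D\subset E$. The {\bf pieces} of $D$ are the closures of the components which remain when the midpoints of the edges in $D$ are removed from $T$. For a piece $P$ we define $\pr_P:S\to S$ as follows. If $\pos(s)\in P$, then $\pr_P(s)=s$. Otherwise $\pr_P(s)$ is the edge of $D$ whose midpoint is the point of $P$ closest to $\pos(s)$. The induced chain map of $C_*(S)$ is also denoted by $\pr_P$.

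\begin{deflem}\label{cut}
For $n\geq1$ put
\begin{equation}
R_D=\sum_P\pr_P:\;C_n(S)\longrightarrow C_n(S),
\end{equation}
where $P$ runs over the pieces of $D$. Let $x=[x_0,\ldots,x_n]$ be a simplex.
\begin{itemize}
\item[a)] The sum $R_Dx$ is finite, $gR_Dg^{-1}=R_{gD}$, and $\partial R_Dx=R_D\partial x$ if $n\geq2$.
\item[b)] $R_{D'}R_D=R_{D\cup D'}$.
\item[c)] $R_Dx=R_{D\cap E(x)}x$, and $E(\pr_Px)\subset E(x)$ whenever $\pr_Px\neq0$.
\item[d)] Let $n\geq2$ and let $m\in T$ be the median of the positions of $x_0,x_1,x_2$. If $\pr_Px\neq0$, then $m$ is an interior point of $P$. In particular $R_Dx$ is either zero or a single simplex.
\end{itemize}
\end{deflem}

\begin{proof}
a) The convex hull of the positions of the $x_i$ meets only finitely many pieces. For every other piece, all $x_i$ have the same image. The remaining assertions are clear.

b) Let $P,P'$ be pieces of $D,D'$. If they have a common vertex, then $P\cap P'$ is a piece of $D\cup D'$, and $\pr_{P'}\pr_P=\pr_{P\cap P'}$. Every piece of $D\cup D'$ arises in this way exactly once. Otherwise $P\cap P'$ is empty or a single midpoint. Then $\pr_{P'}\pr_P$ is a constant map and kills $x$.

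c) If no edge of $D$ separates $x$, the positions of the $x_i$ lie in one piece, and the projections to all other pieces are constant on $x$. Hence $R_Dx=x$. In general we apply this to $D\setminus E(x)$ and use b). An edge separating $\pr_Px$ has its midpoint in the interior of $P$. Projection to $P$ preserves the open sides of such an edge, so it separates $x$ as well.

d) Suppose that $m$ is not an interior point of $P$. Then there is an edge $e\in D$, with midpoint on the boundary of $P$, such that $m$ does not lie in the open side of $e$ which meets $P$. This open side is convex, so it contains the position of at most one of $x_0,x_1,x_2$. Two of these three vertices are therefore sent to $e$, and $\pr_Px=0$. Finally, distinct pieces have disjoint interiors.
\end{proof}

We write $\Theta=R_E$. This is the equivariant map obtained by cutting all edges. Its transpose is the map used in \cite{B6} to extend bounded cocycles from vertex groups to $G$.

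\subsection{A homotopy of linear growth}

For $e\in E$ and a simplex $x$ of degree at least one put
\begin{equation}
h_e(x)=\begin{cases}[e,x_0,\ldots,x_n]&\text{if }e\in E(x),\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{one}
On $C_n(S)$, $n\geq2$, one has $\partial h_e+h_e\partial=Id-R_{\{e\}}$.
\end{lemma}

\begin{proof}
If $e$ does not separate $x$, it separates no face of $x$, and both sides vanish on $x$. Let $e\in E(x)$, and let $I$ be the set of those $i$ for which $x_i$ is the only vertex of $x$ in one of the open sides of $e$. The $i$-th face of $x$ is separated by $e$ exactly when $i\notin I$. Therefore
$$
(\partial h_e+h_e\partial)x\;=\;x-\sum_{i\in I}(-1)^i[e,x_0,\ldots,\widehat{x_i},\ldots,x_n].
$$
The $i$-th summand is $x$ with $x_i$ replaced by $e$. On the other hand, $R_{\{e\}}x$ is the sum of the two symbols obtained by replacing all vertices in one open side by $e$. Such a symbol is zero if that side contains more than one vertex. So the two expressions agree.
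\end{proof}

\begin{prop}\label{nabla}
There are equivariant linear maps $\nabla:C_n(S)\to C_{n+1}(S)$, $n\geq2$, such that
\begin{equation}\label{lin}
\|\nabla x\|_1\leq|x|
\end{equation}
for every simplex $x$, and such that
\begin{equation}\label{hom}
\partial\nabla+\nabla\partial=Id-\Theta\qquad\text{on }C_n(S),\ n\geq3.
\end{equation}
\end{prop}

\begin{proof}
For an enumeration $e_1,\ldots,e_k$ of $E(x)$ put $D_j=\{e_1,\ldots,e_j\}$ and consider the operator
$$
A=\sum_{j=1}^k h_{e_j}R_{D_{j-1}}.
$$
Let $\nabla x$ be the average of $Ax$ over all $k!$ enumerations. This is equivariant, and (\ref{lin}) follows from \ref{cut} d). By \ref{one} and \ref{cut} a), b), c),
$$
(\partial A+A\partial)x=\sum_{j=1}^k(R_{D_{j-1}}-R_{D_j})x=x-\Theta x.
$$
Let $y$ be a face of $x$ of codimension one. By \ref{cut} c), the edges outside $E(y)$ have no influence on $Ay$. Every enumeration of $E(y)$ is induced by the same number of enumerations of $E(x)$. The average of $Ay$ is therefore $\nabla y$, which proves (\ref{hom}).
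\end{proof}

\section{Norm estimates}

\begin{definition}
For $\lambda\geq1$ let $\|-\|_\lambda$ be the weighted $\ell^1$-norm on $C_*(S)$ in which a simplex $x$ has norm $\lambda^{|x|}$. The completion of the coinvariants in the quotient norm is denoted by $C^\lambda_*$.
\end{definition}

Thus $C^1_*=\Cl_*(G,S)$. The boundary operator is bounded on each $C_n^\lambda$, and the natural maps $C_n^\lambda\to C^1_n$ are injective. As in \cite[Section 5]{Pu}, a linear loss is absorbed by lowering the weight.

\begin{lemma}\label{loss}
For $\lambda>1$ and $n\geq2$ the operator $\nabla$ extends to a bounded map $C_n^\lambda\to C^1_{n+1}$, and $\Theta$ extends to a contraction of $C_n^1$.
\end{lemma}

\begin{proof}
Use (\ref{lin}), the inequality $|x|\leq\lambda^{|x|}/\log\lambda$, and \ref{cut} d).
\end{proof}

For $0<p<1$ let $D\subset E$ be the random set which contains each edge with probability $p$, independently of the others. We define
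\begin{equation}
R_p\,x\;=\;{\mathbb E}(R_Dx).
\end{equation}
By \ref{cut} c) this is a finite convex combination. The probability $(1-p)^{|x|}$ that $x$ is not cut is, for one-simplices in a free group, Haagerup's positive definite function \cite{Ha}. The operator $R_p$ is equivariant, commutes with $\partial$ on $C_n(S)$ for $n\geq2$, and satisfies $\Theta R_p=\Theta$.

\begin{prop}\label{smooth}
Let $n\geq2$.
\begin{itemize}
\item[a)] $R_p$ extends to a contraction of $C_n^1$, and $\lim_{p\to0}\|R_pz-z\|_1=0$ for all $z\in C^1_n$.
\item[b)] If $\lambda>1$ and $\lambda^{n+1}(1-p)<1$, then $R_p$ maps $C^1_n$ boundedly into $C^\lambda_n$.
\end{itemize}
\end{prop}

\begin{proof}
a) The first assertion follows from \ref{cut} d). For a simplex $x$ we have
$$\|R_px-x\|_1\leq2\,(1-(1-p)^{|x|}),$$
which tends to zero. Finite chains are dense and the $R_p$ are contractions, so the second assertion follows.

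b) Let $x=[x_0,\ldots,x_n]$ and let $m$ be as in \ref{cut} d). Walk along the geodesic from $m$ to $\pos(x_i)$, endpoints included. Let $N_i$ be the number of midpoints met before the first midpoint of an edge of $D$, or the number of all midpoints met if there is none. Then
$$
{\mathbb P}(N_i\geq k)\leq(1-p)^k .
$$
Suppose that $R_Dx=\pr_Px\neq0$ and that $e$ separates this simplex. The midpoint of $e$ lies on one of our $n+1$ geodesics, because $e\in E(x)$. Both $m$ and this midpoint are interior points of $P$, so the segment between them contains no midpoint of an edge of $D$. Hence
$$|\pr_Px|\leq N_0+\cdots+N_n.$$
H\"older's inequality now gives
$$
\|R_px\|_\lambda\;\leq\;{\mathbb E}\Big(\prod_{i=0}^n\lambda^{N_i}\Big)\;\leq\;\max_i\,{\mathbb E}\big(\lambda^{(n+1)N_i}\big)\;\leq\;\frac1{1-\lambda^{n+1}(1-p)} .
$$
This bound is independent of $x$.
\end{proof}

Nothing of this kind holds in degree one. A long one-simplex falls apart into about $p|x|$ pieces, all of which contribute. For this reason the results of the next section begin in degree three.

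\section{$\ell^1$-homology of groups acting on trees}

\begin{theorem}\label{tree}
Suppose that the edge stabilizers are amenable and that $V_0$ is finite. Let $n\geq3$. Every $\alpha\in\Hl_n(G)$ differs by a null class from an element of the image of
\begin{equation}
\bigoplus_{v\in V_0}\Hl_n(G_v)\longrightarrow\Hl_n(G).
\end{equation}
\end{theorem}

\begin{proof}
The stabilizers of $S$ are amenable. By \ref{amen} we may represent $\alpha$ by a cycle $z\in C_n^1$.

{\bf Step 1:} Fix $p$, and choose $\lambda>1$ with $\lambda^{n+1}(1-p)<1$. By \ref{smooth} b) the chain $z_p=R_pz$ lies in $C_n^\lambda$. The operator $R_p$ is bounded in degrees $n$ and $n-1\geq2$. So the identity $\partial R_p=R_p\partial$ extends to $C_n^1$, and $z_p$ is a cycle.

{\bf Step 2:} By \ref{loss}, applied in degrees $n$ and $n-1$, the identity (\ref{hom}) extends to an identity of bounded maps $C_n^\lambda\to C_n^1$. Since $\Theta z_p=\Theta z$, we find
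$$
z_p-\Theta z=\partial\nabla z_p\qquad\text{in }C_n^1 .
$$
Thus $\Theta z$ is a cycle, and $\alpha-[\Theta z]$ is represented by $z-z_p$ for every $p$. By \ref{smooth} a) this class is null.

{\bf Step 3:} For a vertex $v$ let $S_v\subset S$ consist of the elements with position $v$ and of the edges at $v$. Each simplex $\Theta x$ is contained in some $S_v$. Two different sets $S_v$ have at most one common element. In positive degrees the simplices contained in these sets therefore span a closed subcomplex of $C^1_*$ isomorphic to
$$\bigoplus_{v\in V_0}\Cl_*(G_v,S_v),$$
and $\Theta z$ is a cycle of this subcomplex. The group $G_v$ acts on $S_v$ with amenable stabilizers. By \ref{amen}, applied to $G_v\times\{v\}\subset S_v$ and to $G\times\{v\}\subset S$, the class $[\Theta z]$ is a sum of classes coming from the groups $G_v$.
\end{proof}

\begin{cor}\label{free}
Let $G$ be a countable free group, or an extension of a countable amenable normal subgroup by a finitely generated virtually free quotient. Then every class in $\Hl_n(G)$, $n\geq3$, is null.
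\end{cor}

\begin{proof}
Such a group acts on a countable tree without inversions, with amenable stabilizers and finitely many orbits of vertices. Apply \ref{tree} and \ref{mapping} b).
\end{proof}

\begin{cor}\label{spaces}
Let $Y$ be a finite graph of spaces whose vertex spaces $Y_v$ and edge spaces $Y_e$ are compact connected manifolds, possibly with corners. Let $f:Y\to Z$ be a map to a connected countable CW-complex. Denote by $\Lambda_v,\Lambda_e\subset\pi_1(Z)$ the images of $\pi_1(Y_v)$ and $\pi_1(Y_e)$, and suppose that all $\Lambda_e$ are amenable. For $n\geq3$ every class in $f_*\Hl_n(Y)$ is the sum of a null class and of classes coming from the groups $\Lambda_v$.
\end{cor}

\begin{proof}
We may assume that $Y$ is connected. Choose base points, connecting paths and a maximal subtree of the underlying graph. By van Kampen's theorem, $\pi_1(Y)$ is generated by the groups $\pi_1(Y_v)$ and elements $t_e$. The relations say that $t_e$ conjugates one image of $\pi_1(Y_e)$ to the other, and that $t_e=1$ on the maximal subtree.

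The images of these groups in $\pi_1(Z)$ satisfy the same relations. So the $\Lambda_v$ and $\Lambda_e$ form a graph of groups with injective edge maps. If $G$ is its fundamental group, then $f_*$ factors as
$$\pi_1(Y)\to G\to\pi_1(Z),$$
and the second map restricts to the inclusion on each $\Lambda_v$. Now apply \ref{tree} to the Bass--Serre tree of $G$, and use \ref{mapping} a).
\end{proof}

\section{Fundamental cycles of open manifolds}

\subsection{The contribution of the boundary}

Let $W$ be a compact connected oriented $n$-manifold with non-empty boundary and let $M$ be its interior. A locally finite fundamental cycle $z$ of finite norm will be called {\bf summable}. It defines a class $[z]\in\Hl_n(M)=\Hl_n(W)$. We denote by
\begin{equation}
B(W)\subset\Hl_n(W)
\end{equation}
the image of $\Hl_n(\partial W)$. The following lemma is a companion of L\"oh's finiteness criterion \cite[Section 6]{Lo}, according to which summable fundamental cycles exist if and only if the fundamental class of $\partial W$ vanishes in $\ell^1$-homology.

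\begin{lemma}\label{end}
Let $z$ be a summable fundamental cycle of $M$.
\begin{itemize}
\item[a)] If $z'$ is another one, then $[z]-[z']\in B(W)$.
\item[b)] If a bounded cocycle $\varphi$ vanishes on $B(W)$, then $|\langle\varphi,z\rangle|\leq\|\varphi\|_\infty\cdot\|M\|$.
\item[c)] If all classes in $B(W)$ are null, then $\|M\|=\|[z]\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K\subset M$ be the compact complement of an open collar of $\partial W$. Write $z-z'=\partial u$ with $u$ locally finite. Let $u_0$ be the finite part of $u$ formed by the simplices which meet $K$. Then
$$z-z'-\partial u_0=\partial(u-u_0)$$
is a cycle of finite norm supported in $M\setminus K$, and this set is homotopy equivalent to $\partial W$. This proves a).

In the situation of b) it follows that $\langle\varphi,z\rangle=\langle\varphi,z'\rangle$ for all summable $z'$, whence the estimate.

In the situation of c) it follows that $\|z'\|_1\geq\|[z']\|=\|[z]\|$. Conversely, finite chains are dense and $\partial$ is bounded, so that
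\begin{equation}\label{fin}
\|[z]\|=\inf\{\|z+\partial w\|_1,\ w\text{ a finite chain}\}.
\end{equation}
All the cycles $z+\partial w$ are locally finite fundamental cycles.
\end{proof}

\begin{cor}\label{lip}
Suppose in addition that $M$ is locally symmetric of non-compact type and finite volume. If all classes in $B(W)$ are null, then $\|M\|=\|M\|_\Lip$.
\end{cor}

\begin{proof}
By \ref{LS} there is a summable Lipschitz fundamental cycle $z$ with $str(z)=z$. For a finite chain $w$ the cycle
$$str(z+\partial w)=z+\partial\,str(w)$$
is a Lipschitz fundamental cycle of norm at most $\|z+\partial w\|_1$. By (\ref{fin}) and \ref{end} c) we get $\|M\|_\Lip\leq\|M\|$.
\end{proof}

\subsection{Volume cocycles}

Let $X$ be an oriented symmetric space of non-compact type and dimension $n$, and let $H$ be the identity component of its isometry group. The signed volume of geodesic simplices is a continuous $H$-invariant cocycle $v$ on $X^{n+1}$. It corresponds to the volume form under the van Est isomorphism \cite{Du}. By a {\bf bounded volume cocycle} we mean a bounded cocycle of the form $c=v+\delta\beta$, with $\beta$ continuous and $H$-invariant. Evaluation on an orbit gives a class $[c]\in H^n_b(H)$.

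We quote the following facts for irreducible $X$. Bounded volume cocycles exist. For $X=SL_3(\R)/SO(3)$ this is proved in \cite{Bu1}. In all other cases one may take the signed volume of straight simplices, for a $C^1$ straightening which commutes with all isometries of $X$. This is the geodesic straightening in rank one \cite{IY} and the barycentric straightening in higher rank \cite{LaS}, \cite{LW}.

\begin{lemma}\label{parab}
Every $X$ has a bounded volume cocycle $c$ such that $[c]$ restricts to zero on all proper parabolic subgroups of $H$.
\end{lemma}

\begin{proof}
The van Est isomorphism is multiplicative, so the cup product of bounded volume cocycles of the irreducible factors is one for $X$. A proper parabolic subgroup projects to a proper parabolic subgroup in at least one factor. We may therefore assume that $X$ is irreducible.

It suffices to consider standard maximal parabolic subgroups $P=L\ltimes U$, with $L$ stable under the Cartan involution $\theta$ at a point $o\in X$. As $U$ is nilpotent, \ref{mapping} b) reduces us to showing that $[c]$ vanishes on $L$.

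Suppose that $c$ comes from a straightening. Grade the Lie algebra of $H$ by the coefficient of the simple restricted root which defines $P$. Let $\sigma$ be the automorphism which is $(-1)^k$ in degree $k$. It commutes with $\theta$ and with the adjoint action of $L$. So it defines an isometry $\sigma\neq id$ of $X$ which fixes the orbit $Lo$ pointwise. A straight simplex with vertices in $Lo$ lies in the fixed set of $\sigma$, which has dimension less than $n$. Hence $c$ vanishes on $(Lo)^{n+1}$.

Let now $X=SL_3(\R)/SO(3)$. The geodesic symmetry $s$ at $o$ reverses the orientation, since $n=5$. Replacing $c$ by $\frac12(c-s^*c)$ we may assume that $\theta^*[c]=-[c]$. The automorphism $\theta$ is inner on $[L,L]=SL_2(\R)$. So $[c]$ vanishes on $[L,L]$, and by \ref{mapping} c) it vanishes on $L$.
\end{proof}

If $M=\Gamma\backslash X$ with $\Gamma\subset H$, an invariant cochain on $X$ defines a singular cochain on $M$ by evaluation on the vertices of lifted simplices.

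\begin{lemma}\label{pair}
Let $M$ have finite volume, let $c$ be a bounded volume cocycle, and let $z$ be a summable Lipschitz fundamental cycle with $str(z)=z$. Then $\langle c,z\rangle=\vol(M)$.
\end{lemma}

\begin{proof}
The cochain $\beta$ is continuous and $H$-invariant, hence bounded on tuples of bounded diameter. The series $\langle\delta\beta,z\rangle$ may therefore be rearranged to give $\langle\beta,\partial z\rangle=0$. Finally $\langle v,z\rangle=\vol(M)$ by \ref{LS} c).
\end{proof}

\section{Main results}

\begin{theorem}\label{main}
For $i=1,2$ let $M_i$ be the interior of a compact connected oriented $n_i$-manifold $W_i$ with non-empty boundary. Suppose that $\|M_i\|<\infty$ and that the fundamental group of each component of $\partial W_i$ has amenable image in $\pi_1(W_i)$. Then
\begin{equation}
\|M_1\|\cdot\|M_2\|\;\leq\;\|M_1\times M_2\|\;\leq\;\binom{n_1+n_2}{n_1}\|M_1\|\cdot\|M_2\| .
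\end{equation}
\end{theorem}

\begin{proof}
Since $\|\R\|=\infty$, we have $n_i\geq2$. Put $n=n_1+n_2$ and $W=W_1\times W_2$.

{\bf Step 1:} Let $z_i$ be a summable fundamental cycle of $M_i$. The shuffle product $z_1\times z_2$ is a locally finite fundamental cycle of $M_1\times M_2$ of norm at most $\binom n{n_1}\|z_1\|_1\|z_2\|_1$. This proves the upper bound.

{\bf Step 2:} By \ref{mapping} we have $B(W_i)=0$. According to \ref{end} c) and (\ref{HB}) there are bounded cocycles $\varphi_i$ with
$$\|\varphi_i\|_\infty\leq1,\qquad\langle\varphi_i,z_i\rangle=\|M_i\|.$$
Their cross product $\varphi=\varphi_1\times\varphi_2$ has norm at most one, and
$$
|\langle\varphi,z_1\times z_2\rangle|=\|M_1\|\cdot\|M_2\| .
$$
The usual proof of this formula applies to $\ell^1$-cycles, because the natural Eilenberg--Zilber homotopies are bounded in each degree.

{\bf Step 3:} The boundary of $W$ is a finite graph of spaces. Its vertex spaces are $W_1\times Y_2$ and $Y_1\times W_2$, and its edge spaces are $Y_1\times Y_2$, where $Y_i$ runs over the components of $\partial W_i$. Let $A_i$ be the image of $\pi_1(Y_i)$ in $\pi_1(W_i)$. In the notation of \ref{spaces}, the groups $\Lambda_e=A_1\times A_2$ are amenable, and the groups $\Lambda_v$ are
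\begin{equation}\label{vert}
\pi_1(W_1)\times A_2\qquad\text{and}\qquad A_1\times\pi_1(W_2).
\end{equation}
The class of $\varphi_i$ restricts to zero on $A_i$. Hence the class of $\varphi$ restricts to zero on every $\Lambda_v$. As $n\geq3$, Corollary \ref{spaces} shows that $\varphi$ vanishes on $B(W)$. The lower bound now follows from Step 2 and \ref{end} b).
\end{proof}

The finiteness hypothesis is automatic if $n_i\geq2$ and the boundary components themselves have amenable fundamental groups. Cusped hyperbolic manifolds are of this kind and have positive simplicial volume \cite{Gr}. So every product of two of them has positive simplicial volume. For surfaces we can say more.

\begin{theorem}
Let $\Sigma_1,\Sigma_2$ be non-compact oriented hyperbolic surfaces of finite area. Then
\begin{equation}
\|\Sigma_1\times\Sigma_2\|=6\,\chi(\Sigma_1)\,\chi(\Sigma_2).
\end{equation}
\end{theorem}

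\begin{proof}
Here each of the groups (\ref{vert}) is the product of $\Z$ with a finitely generated free group. By \ref{free} and \ref{spaces}, all classes in $B(W)\subset\Hl_4(W)$ are null. Corollary \ref{lip}, Theorem \ref{LS} a) and Bucher's constant give
$$
\|\Sigma_1\times\Sigma_2\|=\frac3{2\pi^2}\,\vol(\Sigma_1\times\Sigma_2)=\frac3{2\pi^2}\cdot4\pi^2\,\chi(\Sigma_1)\chi(\Sigma_2).\qedhere
$$
\end{proof}

We turn to arithmetic groups. Let ${\bf G}$ be a connected semisimple algebraic group over $\Q$, let $X$ be the symmetric space of ${\bf G}(\R)$, and let $\Gamma\subset{\bf G}(\Q)\cap{\bf G}(\R)^0$ be a torsion-free arithmetic subgroup. For a rational parabolic subgroup ${\bf P}$ we put $\Gamma_{\bf P}=\Gamma\cap{\bf P}(\Q)$.

\begin{theorem}\label{arith}
Let $M=\Gamma\backslash X$.
\begin{itemize}
\item[a)] If ${\bf G}$ has $\Q$-rank one, then $\|M\|>0$.
\item[b)] If ${\bf G}$ has $\Q$-rank two and the groups $\Gamma_{\bf P}$ are amenable for minimal ${\bf P}$, then $\|M\|>0$.
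\item[c)] If ${\bf G}$ is split over $\Q$ and has rank two, then for every closed oriented quotient $N$ of $X$
\begin{equation}
\frac{\|M\|}{\vol(M)}=\frac{\|N\|}{\vol(N)} .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
Let $W$ be the Borel--Serre compactification of $M$ \cite{BS}. It is a compact manifold with corners. Its boundary faces correspond to the $\Gamma$-conjugacy classes of proper rational parabolic subgroups, and the face of ${\bf P}$ has fundamental group $\Gamma_{\bf P}$.

In $\Q$-rank one these faces are the components of $\partial W$. In $\Q$-rank two, $\partial W$ is a finite graph of spaces. The vertex spaces are the closed faces of the maximal parabolic subgroups, and the edge spaces are the faces of the minimal ones. The latter have amenable fundamental groups, by assumption in b), and in c) because minimal parabolic subgroups are then solvable. Moreover $n=\dim X\geq4$ in $\Q$-rank two, so that \ref{spaces} applies. In all three cases, every class in $B(W)$ is thus the sum of a null class and of classes coming from groups $\Gamma_{\bf P}$ with ${\bf P}$ maximal.

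a), b) Choose $c$ as in \ref{parab}. Each $\Gamma_{\bf P}$ acts on $X$ through a proper parabolic subgroup of $H$. Hence $c$ vanishes on $B(W)$. By \ref{LS}, \ref{pair} and \ref{end} b),
$$
\|M\|\geq\vol(M)/\|c\|_\infty>0 .
$$

c) A maximal rational parabolic subgroup now has a rational epimorphism onto $PGL_2$ with solvable kernel. The image of $\Gamma_{\bf P}$ is an arithmetic subgroup of $PGL_2(\Q)$, hence finitely generated and virtually free. By \ref{free} all classes in $\Hl_n(\Gamma_{\bf P})$ are null, and therefore so are all classes in $B(W)$. The assertion follows from \ref{lip} and \ref{LS} a).
\end{proof}

The hypothesis of b) holds if ${\bf G}$ is quasi-split, and also if its real rank is two. Together with the vanishing theorem of \cite{LS1} this decides the question completely for quasi-split groups, which have no compact real factors.

\begin{cor}
If ${\bf G}$ is quasi-split over $\Q$ and of adjoint type, then $\|\Gamma\backslash X\|>0$ if and only if the $\Q$-rank of ${\bf G}$ is at most two.
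\end{cor}

\begin{thebibliography}{BKK}

\bibitem[BFS]{BFS} U.~Bader, A.~Furman, R.~Sauer, Efficient subdivision in hyperbolic groups and applications, Groups Geom. Dyn. 7 (2013).

\bibitem[BS]{BS} A.~Borel, J.-P.~Serre, Corners and arithmetic groups, Comment. Math. Helv. 48 (1973).

\bibitem[Bu1]{Bu1} M.~Bucher-Karlsson, Simplicial volume of locally symmetric spaces covered by $SL_3\R/SO(3)$, Geom. Dedicata 125 (2007).

\bibitem[Bu2]{Bu2} M.~Bucher-Karlsson, The simplicial volume of closed manifolds covered by ${\mathbb H}^2\times{\mathbb H}^2$, J. Topol. 1 (2008).

\bibitem[B+]{B6} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini, M.~B.~Pozzetti, Isometric embeddings in bounded cohomology, J. Topol. Anal. 6 (2014).

\bibitem[BF]{BF} M.~Bucher, R.~Frigerio, Cup products with volume classes in bounded cohomology, arXiv:2611.32555.

\bibitem[BKK]{BKK} M.~Bucher, I.~Kim, S.~Kim, Proportionality principle for the simplicial volume of families of $\Q$-rank 1 locally symmetric spaces, Math. Z. 276 (2014).

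\bibitem[Du]{Du} J.~Dupont, Simplicial de Rham cohomology and characteristic classes of flat bundles, Topology 15 (1976).

\bibitem[Fr]{Fr} R.~Frigerio, Bounded cohomology of discrete groups, Math. Surveys Monogr. 227, AMS (2017).

\bibitem[FM]{FM} R.~Frigerio, M.~Moraschini, Gromov's theory of multicomplexes with applications to bounded cohomology and simplicial volume, Mem. Amer. Math. Soc. 283 (2023).

\bibitem[FPS]{FPS} R.~Frigerio, M.~B.~Pozzetti, A.~Sisto, Extending higher dimensional quasi-cocycles, J. Topol. 8 (2015).

\bibitem[Gr]{Gr} M.~Gromov, Volume and bounded cohomology, Publ. Math. IH\'ES 56 (1982).

\bibitem[Ha]{Ha} U.~Haagerup, An example of a non nuclear $C^*$-algebra which has the metric approximation property, Invent. Math. 50 (1979).

\bibitem[He]{He} N.~Heuer, Cup product in bounded cohomology of the free group, arXiv:1710.03193.

\bibitem[IY]{IY} H.~Inoue, K.~Yano, The Gromov invariant of negatively curved manifolds, Topology 21 (1982).

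\bibitem[LaS]{LaS} J.-F.~Lafont, B.~Schmidt, Simplicial volume of closed locally symmetric spaces of non-compact type, Acta Math. 197 (2006).

\bibitem[LW]{LW} J.-F.~Lafont, S.~Wang, Barycentric straightening and bounded cohomology, J. Eur. Math. Soc. 21 (2019).

\bibitem[Lo]{Lo} C.~L\"oh, Isomorphisms in $\ell^1$-homology, M\"unster J. Math. 1 (2008).

\bibitem[LMR]{LMR} C.~L\"oh, M.~Moraschini, G.~Raptis, On the simplicial volume and the Euler characteristic of (aspherical) manifolds, Res. Math. Sci. 9 (2022).

\bibitem[LS1]{LS1} C.~L\"oh, R.~Sauer, Degree theorems and Lipschitz simplicial volume for nonpositively curved manifolds of finite volume, J. Topol. 2 (2009).

\bibitem[LS2]{LS2} C.~L\"oh, R.~Sauer, Simplicial volume of Hilbert modular varieties, Comment. Math. Helv. 84 (2009).

\bibitem[Mi]{Mi} Y.~Mitsumatsu, Bounded cohomology and $l^1$-homology of surfaces, Topology 23 (1984).

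\bibitem[Mo]{Mo} N.~Monod, Continuous bounded cohomology of locally compact groups, Lecture Notes in Math. 1758, Springer (2001).

\bibitem[Pu]{Pu} M.~Puschnigg, Local cyclic homology of group Banach algebras I: Hyperbolic groups, arXiv:1612.07588.

\bibitem[So]{So} T.~Soma, Bounded cohomology and topologically tame Kleinian groups, Duke Math. J. 88 (1997).

\end{thebibliography}

\end{document}
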